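\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\chow}{\mathrm{CH}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\title{A converse to Bogomolov's inequality\\ in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a smooth polarized variety $(X,H)$ of dimension at least three, in
characteristic zero, consider a $K$-theory class of positive rank with $c_1=0$
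and with $c_2$ a positive multiple of $H^2$. We prove that all its large
multiples are classes of stable vector bundles, however small $c_2$ is and
whatever the higher Chern classes are. For arbitrary $c_1$ and $c_2$, we prove
that the existence of a stable multiple depends, away from a boundary, only on
the Chern character in degrees at most two.
\end{abstract}

\section{Introduction}

Fix a smooth projective variety $X$ of dimension $n$ over an algebraically
closed field of characteristic zero, and an ample divisor $H$ on it.

Mistretta \cite{mis} proved that stable vector bundles generate the
Grothendieck group $K(X)$ and the rational Chow ring $\chow^*_\qq(X)$. This
leaves open which classes are represented by a single stable bundle. The basic
obstruction is Bogomolov's inequality: a stable bundle of rank $r$ satisfies
$$\Delta\cdot H^{n-2}\geqslant 0,\qquad\text{where }\Delta=2rc_2-(r-1)c_1^2 .$$
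One may expect further inequalities, which bound the higher Chern characters.

Our main result (Theorem \ref{main}) says that for $n\geqslant3$ no further
inequality survives once we allow multiples of the class. \emph{If
$\eta\in K(X)$ has positive rank, $c_1(\eta)=0$, and $c_2(\eta)$ is a positive
rational multiple of $H^2$, then $k\eta$ is the class of a stable vector bundle
for every $k\gg0$.} Nothing is assumed on $c_3,\dots,c_n$, or on the size of
$c_2$. In particular, for every cycle $\alpha$ with components in codimension at
least three and every rational $\varepsilon>0$, there is a stable bundle $E$ with
$$\ch(E)=\rk(E)\cdot(1-\varepsilon H^2+\alpha)\quad\text{in }\chow^*_\qq(X).$$
The theorem has a version for arbitrary $c_1$ and $c_2$. Start from
$\ch(G)/\rk(G)$ for any stable bundle $G$, subtract $\varepsilon H^2$, and change
the terms of degree at least three at will. The result is again of the form
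$\ch(E)/\rk(E)$ with $E$ stable.

On $\pp^n$ with $n\geqslant 3$ this solves the existence problem up to
multiples, when the slope is an integer: the large multiples of a class are
represented by stable bundles if and only if $\Delta>0$.

This should be compared with the classification of Dr\'ezet and Le Potier
\cite{dlp} on $\pp^2$, where the same statement is false. In higher dimension
Maruyama \cite{mar} constructed stable bundles of every rank $r\geqslant n$ with
given $c_1$ and large $c_2\cdot H^{n-2}$. For Calabi--Yau threefolds, Douglas,
Reinbacher and Yau \cite{dry} conjectured a sufficient condition for the
existence of stable reflexive sheaves, which includes a bound on $\ch_3$.
Bayer, Macr\`\i\ and Toda \cite{bmt} proposed a homogeneous inequality involving
$\ch_3$ for tilt-stable objects. By Corollary \ref{cyl}, a closed condition of
this homogeneous kind which holds for all slope stable bundles is a consequence
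of conditions on $\ch_0$, $\ch_1$ and $\ch_2$.

Several ideas come from earlier work. The elementary transformations of Section
\ref{rank} are those of Maruyama, and working modulo powers of $\oo_X(H)$ is the
point of view of \cite{mis}. The homogeneous bundles of Section \ref{poly} are
examples of the supernatural bundles of Eisenbud and Schreyer \cite{es}. The
bundles of Section \ref{stab} are modelled on the syzygy bundles of
\cite{mis,elm,rek}.

We first treat a fixed rank, where we control the class only up to a polynomial
in $\oo_X(H)$. Next we use Schur functors and tensor products to reach any
prescribed Chern character, up to a multiple, with a polystable bundle. Finally
we turn polystable bundles of large rank into stable ones, with an error which
in the limit lies in codimension $n$. When $n\geqslant3$ this error can be
cancelled in advance.

\subsection{Notations}

We always assume $n\geqslant2$. Stability is slope stability with respect to
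$H$, and $\deg F=c_1(F)\cdot H^{n-1}$. The main theorem does not change when $H$
is replaced by a multiple, so we take $H$ very ample and write $F(m)$ for
$F(mH)$.

For a sheaf or a class $\eta\in K(X)$ of positive rank we put
$$\nu(\eta)=\frac{\ch(\eta)}{\rk(\eta)}=1+\nu_1(\eta)+\dots+\nu_n(\eta)
\in\chow^*_\qq(X).$$
Recall that $\ch$ induces an isomorphism $K(X)\otimes\qq\cong\chow^*_\qq(X)$.
The symbol $\equiv$ denotes algebraic equivalence in $\chow^*_\qq(X)$.

Let $u=[\oo_X(-1)]$. Since $(1-u)^{n+1}=0$, the element $u$ is a unit of the
subring $\zz[u]\subset K(X)$. We put
$$J=(1-u)^2\,\zz[u].$$
This is a free abelian group, and $\ch$ identifies $J\otimes\qq$ with the span
of $H^2,\dots,H^n$.

If $F$ is a saturated subsheaf of a vector bundle $A$, we write
$F^\perp=(A/F)^\vee$. It is a saturated subsheaf of $A^\vee$, of degree
$\deg F-\deg A$.

We will use the following standard facts.
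\begin{enumerate}
\item[(F1)] Tensor products of polystable vector bundles are polystable, and
hence so are their Schur functors. The pull-back of a polystable bundle by a
finite surjective morphism of smooth projective varieties is polystable for the
pulled-back polarization \cite[Section 3.2]{hl}.
\item[(F2)] (Grothendieck) The saturated subsheaves of a fixed vector bundle whose
degree is bounded below form a bounded family \cite[Lemma 1.7.9]{hl}.
\item[(F3)] (Le Potier--Simpson) For a torsion free sheaf $F$, the number $h^0(F)$
is bounded in terms of upper bounds for $\rk F$ and $\mu_{\max}(F)$
\cite[Theorem 3.3.1]{hl}. The same then holds for $\dim\Hom(A,F)$ with $A$ fixed,
as $A$ is a quotient of a sum of line bundles $\oo_X(-t)$.
\end{enumerate}

\section{Stable bundles of a given rank}
\label{rank}

The aim of this section is the following statement.

\begin{prop}
\label{fixed}
Let $\eta\in K(X)$ have rank $r\geqslant n$. There is a stable vector bundle $E$
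with $[E]-\eta\in J$. Moreover, the differences of the classes of such bundles
generate $J$.
\end{prop}

\subsection{A pair of elementary transformations}

Let $B$ be a vector bundle, let $D,D'\in|dH|$ be distinct smooth irreducible
divisors, and put $\delta=\deg D=dH^n$. Suppose we are given surjections
$$q\colon B\to\oo_D(m),\qquad q'\colon B_1^\vee\to\oo_{D'}(m'),
\qquad\text{where }B_1=\ker q .$$
Both $B_1$ and $E=(\ker q')^\vee$ are vector bundles, and $B_1\subset E$ has
quotient $\oo_{D'}(d-m')$. Hence
\begin{equation}
\label{class}
[E]-[B]=(1-u^d)(u^{m'-d}-u^{-m})\in J .
\end{equation}
In particular $B$ and $E$ have the same slope $\mu$. For a sheaf $F$ we put
$$e(F)=\deg F-\mu\rk F .$$

Let $F\subset B$ be saturated. Put $F_1=F\cap B_1$, and let $\widetilde F$ be the
saturation of $F_1$ in $E$. As $B$ and $E$ have the same generic fibre, every
saturated subsheaf of $E$ arises in this way.

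\begin{lem}
\label{degree}
Put $a=0$ if $q(F)=0$, and $a=1$ otherwise. Put $a'=0$ if $q'(F_1^\perp)=0$, and
$a'=1$ otherwise. Then
$$e(\widetilde F)=e(F)+(1-a-a')\,\delta .$$
\end{lem}

\begin{proof}
A nonzero subsheaf of a line bundle on $D$ or $D'$ has degree $\delta$ as a
sheaf on $X$. So $\deg F_1=\deg F-a\delta$. Since
$\widetilde F^\perp=F_1^\perp\cap E^\vee$, we get in the same way
$$\deg\widetilde F-\deg E=\deg F_1-\deg B_1-a'\delta .$$
We conclude using $\deg E=\deg B_1+\delta$.
\end{proof}

\begin{lem}
\label{general}
Let $A$ be a vector bundle of rank at least $n$, let $D$ be a smooth irreducible
divisor, and let $c\in\rr$. For all $m\gg0$, a general map
$q\colon A\to\oo_D(m)$ is surjective, and is nonzero on every nonzero saturated
subsheaf $F\subset A$ with $\deg F\geqslant c$.
\end{lem}

\begin{proof}
By (F2) these subsheaves are parametrized by a scheme of finite type, of
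dimension at most $t$, say. For $m\gg0$ the sections of $A^\vee(m)|_D$ take
arbitrary values at any $t+1$ distinct points. As $\rk A>\dim D$, a general
section vanishes nowhere. Each $F$ is a subbundle of $A$ outside codimension two,
and so at $t+1$ general points of $D$. Therefore the maps $q$ with $q(F)=0$ form a
subspace of codimension at least $t+1$, and the union of these subspaces is not
dense.
\end{proof}

\subsection{Proof of the proposition}

We first find a vector bundle $B$ with $[B]-\eta\in J$. Write $\eta=[A]-[A']$
with $A,A'$ locally free, and let $A''$ be the kernel of a surjection
$\oo_X(-t)^{\oplus s}\to A'$. Then $B=A\oplus A''$ satisfies $[B]-\eta\in\zz[u]$.
We can raise the rank of $B$ by adding trivial summands. While it exceeds $n$, we
can lower it by dividing by a subbundle $\oo_X(-t)$ with $t\gg0$. So we may
assume that $\rk B=r$, and then $[B]-\eta$ is an integer multiple of $1-u$ modulo
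$J$. Replacing $B$ by the kernel of a surjection onto $\oo_D(m)$, with $D\in|H|$,
subtracts $1-u$ modulo $J$. The same operation on $B^\vee$ adds $1-u$. After
finitely many steps $[B]-\eta\in J$.

Let $e_0$ be the maximum of $e(F)$ over the subsheaves of $B$, and choose any $d$
with $\delta=dH^n>e_0$. Consider the saturated subsheaves $0\neq F\subsetneq B$
with $e(F)\geqslant-\delta$. By Lemma \ref{general} there is a surjection $q$
with $a=1$ for all of them. The corresponding subsheaves
$F_1^\perp\subset B_1^\vee$ are nonzero and have degree bounded below. So for
every $m'\gg0$ there is a surjection $q'$ with $a'=1$ for all of them. For these
$F$, Lemma \ref{degree} gives $e(\widetilde F)\leqslant e_0-\delta<0$. If instead
$e(F)<-\delta$, it gives $e(\widetilde F)\leqslant e(F)+\delta<0$. Thus $E$ is
stable, and $[E]-\eta\in J$ by (\ref{class}).

Replacing $m'$ by $m'+1$ changes $[E]$ by $-(1-u)(1-u^d)u^{m'-d}$. Since $u$ is a
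unit, these elements generate $(1-u)(1-u^d)\zz[u]$ as a group. We may use $d+1$
as well as $d$, and $(1-u^{d+1})-(1-u^d)=u^d(1-u)$. So the differences generate
$J$. \qed

\section{Polystable bundles with small discriminant}
\label{poly}

We now allow the rank to grow, and ask only for polystability.

\begin{prop}
\label{polyst}
Let $\xi=1+\xi_2+\dots+\xi_n$, with $\xi_p\in\chow^p_\qq(X)$. Suppose that
$\xi_2\equiv-\varepsilon H^2$ for a rational number $\varepsilon>0$. Then
$\xi=\nu(B)$ for some polystable vector bundle $B$.
\end{prop}

\subsection{Two limits}

Under a Schur functor of size $s$, the class $\nu_p$ grows like $s^p$. This lets
a term of degree $p\geqslant3$ dominate the discriminant, and we need to know
the leading coefficient in two cases.

Fix a finite morphism $\pi\colon X\to\pp^n$ with $\pi^*\oo(1)=\oo_X(1)$, and let
$T=T_{\pp^n}(-1)$. For integers $\lambda_1\geqslant\dots\geqslant\lambda_n$, the
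bundle $S_\lambda=\pi^*\mathbb S^\lambda T$ is polystable by (F1), because $T$ is
stable. We denote by $\sigma_p$ and $h_p$ the elementary and the complete
symmetric polynomials of degree $p$.

\begin{lem}
\label{homog}
Let $a_1\geqslant\dots\geqslant a_n$ be integers with sum zero. Then
$\nu_1(S_{sa})=0$ for $s\geqslant1$, each $\nu_p(S_{sa})$ is a multiple of $H^p$,
and
$$\lim_{s\to\infty}s^{-p}\,\nu_p(S_{sa})=\frac{(n-p)!}{n!}\,\sigma_p(a)\,H^p .$$
For $3\leqslant p\leqslant n$ the number $\sigma_p(a)$ takes both signs as $a$
varies, and $\sigma_2(a)<0$ for $a\neq0$.
\end{lem}

\begin{proof}
Bott's theorem and the Weyl dimension formula give
$$\chi\big(\pp^n,(\mathbb S^\lambda T)(t)\big)
=\frac{\rk\mathbb S^\lambda T}{n!}\prod_{i=1}^n(t+\lambda_i+n+1-i).$$
Put $\rho=(n,n-1,\dots,1)$. Comparing coefficients of $t$ with Riemann--Roch and
pulling back to $X$, we find
$$\nu(S_\lambda)\cdot\pi^*\td(\pp^n)
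=\sum_{p=0}^n\frac{(n-p)!}{n!}\,\sigma_p(\lambda+\rho)\,H^p .$$
This gives $\nu_1(S_\lambda)=\frac1n(\sum\lambda_i)H$, and the limit.

If $a$ has exactly $p$ nonzero entries, then $\sigma_p(a)$ is their product. It
is negative for the entries $1,\dots,1,1-p$. For $p\geqslant3$ it is positive for
the entries $2,\dots,2,2-p,2-p$. Finally $2\sigma_2(a)=-\sum a_i^2$.
\end{proof}

\begin{lem}
\label{sym}
Let $G$ be a vector bundle of rank $n$ with Chern roots $y_1,\dots,y_n$. In the
finite dimensional space of symmetric polynomials of degree $p$ in the $y_i$,
$$\lim_{s\to\infty}s^{-p}\,\nu_p(\Sym^sG)=\frac{(n-1)!}{(n-1+p)!}\,h_p(y).$$
Moreover $h_p(y)-(p-1)!\ch_p(G)$ is a polynomial in
$\ch_1(G),\dots,\ch_{p-1}(G)$.
\end{lem}

\begin{proof}
The class $\nu_p(\Sym^sG)$ is the average of $(\sum m_iy_i)^p/p!$ over the
nonnegative integers $m_i$ with sum $s$. So the limit is the average of
$(\sum t_iy_i)^p/p!$ over the standard simplex. There the monomial $t^\beta$ has
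average $(n-1)!\,\beta!/(n-1+|\beta|)!$, which gives the formula. The last
statement follows from
$\sum_p h_p(y)=\exp\big(\sum_{j\geqslant1}(j-1)!\ch_j(G)\big)$.
\end{proof}

\subsection{Proof of the proposition}

Let $\mathcal P$ be the set of classes $\nu(B)$, for $B$ a polystable bundle with
$\nu_1(B)=0$. It contains $1$. Taking direct sums shows that it is closed under
rational convex combinations, and by (F1) it is closed under products.

\medskip
\emph{Step 1: the cone generated by $\mathcal P-1$.}
Suppose first that $\xi_2=-\varepsilon H^2$. Let $A\subset\chow^*_\qq(X)$ be the
graded subalgebra generated by $H$ and the $\xi_p$. It is finite dimensional.
Put
$$V=\qq H^2\oplus A^3\oplus\dots\oplus A^n,\qquad
P=\{v\in V : 1+v\in\mathcal P\}.$$
Note that $V$ is closed under products. Let $W\subset V_\rr$ be the closed convex
cone generated by $P$. We claim that
\begin{equation}
\label{half}
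W\supset\rr_{\leqslant0}H^2\oplus A^3_\rr\oplus\dots\oplus A^n_\rr .
\end{equation}

We use descending induction on $p$. Let $2\leqslant p\leqslant n$, and assume that
$W$ contains $A^j_\rr$ for all $j>p$. Suppose that $B_s$ is a sequence of
polystable bundles with $\nu(B_s)\in1+V$, such that $s^{-j}\nu_j(B_s)$ has a
limit $\beta_j$ for every $j$. Then $s^{-p}\sum_{j=2}^p\nu_j(B_s)$ lies in $W$ and
tends to $\beta_p$. So $\beta_p\in W$.

Taking $B_s=S_{sa}$, Lemma \ref{homog} shows that $\pm H^p\in W$ if
$p\geqslant3$, and that $-H^2\in W$ if $p=2$.

Now let $p\geqslant3$ and $\alpha\in A^p$. For some integer $k>0$ there is a class
in $K(X)$ with Chern character $n+k\alpha$. By Proposition \ref{fixed} there is a
stable bundle $G$ of rank $n$ with
$$\ch(G)\in n+k\alpha+\qq H^2+\dots+\qq H^n .$$
Take $B_s=\Sym^sG$, which is polystable and has $\nu(B_s)\in 1+V$. By Lemma
\ref{sym}, $\beta_p$ is a positive multiple of $\alpha$ plus a multiple of $H^p$.
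Hence $\alpha\in W$. As $\alpha$ is arbitrary, $A^p_\rr\subset W$. This proves
(\ref{half}).

\medskip
\emph{Step 2: extracting a root.}
By (\ref{half}), the element $\log\xi\in V$ lies in the interior of $W$. So it
lies in the interior of the cone generated by finitely many elements
$v_1,\dots,v_l$ of $P$. The elements $\xi^{1/k}-1$ belong to $V$, and
$k(\xi^{1/k}-1)$ tends to $\log\xi$. Hence for $k\gg0$ the element $\xi^{1/k}-1$ is
a convex combination of $0,v_1,\dots,v_l$. The coefficients can be taken rational,
since all these vectors are rational. Thus $\xi^{1/k}\in\mathcal P$, and therefore
$\xi\in\mathcal P$.

\medskip
\emph{Step 3: algebraic equivalence.}
In general $z=\xi_2+\varepsilon H^2$ is algebraically trivial. So there are a
smooth connected projective curve $C$, of genus $g$ say, points $w_0,w_1\in C$,
and $\Gamma\in\chow^2_\qq(C\times X)$, such that $\Gamma_{w_0}=0$ and
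$\Gamma_{w_1}=z$. Choose a class in $K(C\times X)$ with Chern character
$n+k\Gamma$, where $k>0$. Apply Proposition \ref{fixed} to its restriction to the
geometric generic fibre over $C$. The resulting bundle, and the equality in
$K$-theory which it satisfies, spread out over an open subset of a finite cover
of $C$. Stability is an open condition. We obtain a number $c\in\qq$, a dense open
set $U\subset C$, and for every $w\in U$ a stable bundle $G_w$ of rank $n$ with
$$\ch_1(G_w)=0,\qquad\ch_2(G_w)=k\,\Gamma_w-cH^2 .$$

For every $M$ the divisor $M(w_1-w_0)+(2g+1)w_0$ is very ample, so it is linearly
equivalent to a sum of $2g+1$ points of $U$. Take $M\gg0$. Let $G$ be the direct
sum of the corresponding bundles $G_w$ and of a trivial bundle, chosen so that
$\rk G=kM$. Then $\nu(G)\in\mathcal P$, and
$$\nu_2(G)=z-\frac{(2g+1)c}{kM}\,H^2 .$$
The degree two term of $\xi\cdot\nu(G)^{-1}$ is therefore a negative multiple of
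$H^2$. By Step 2 this class lies in $\mathcal P$, and hence so does $\xi$. \qed

\section{From polystable to stable bundles}
\label{stab}

Throughout this section $G_1,\dots,G_l$ are pairwise non-isomorphic stable vector
bundles of the same slope $\mu$. We consider the bundles
$$G=\bigoplus_iG_i\otimes V_i,\qquad V_i=\Hom(G_i,G),$$
with arbitrary multiplicities. Put $\kappa=0$ if $n$ is odd, and $\kappa=-4$ if
$n$ is even.

\begin{prop}
\label{stabil}
There is a sequence $\theta_N\in J$, depending only on the $G_i$, with
$$\lim_{N\to\infty}\frac{\ch(\theta_N)}{N}=\kappa H^n,$$
and with the following property. For $N\gg0$ and for every $G$ as above of rank
$N$, the class $[G]+\theta_N$ is the class of a stable vector bundle.
\end{prop}

It will be essential that $\kappa$ does not depend on the $G_i$.

\subsection{Proof of the proposition}

We again use a pair of elementary transformations. Lemma \ref{general} gives no
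control of $m$ in terms of $N$, and the next lemma takes its place. As before
$e(F)=\deg F-\mu\rk F$, so that $e\leqslant0$ on subsheaves of $G$.

\begin{lem}
\label{small}
For every $\delta\geqslant0$ there is a constant $R(\delta)$, independent of the
$V_i$, with the following property. If $F\subset G$ is saturated,
$e(F)\geqslant-\delta$, and $\Hom(G_i,F)=0$ for all $i$, then
$\rk F\leqslant R(\delta)$. One can take $R(0)=0$.
\end{lem}

\begin{proof}
Here ``bounded'' means bounded in terms of $\delta$ and the $G_i$. Let $Q=G/F$,
and write $G$ as a direct sum of stable bundles. Among the partial sums which
surject onto $Q$ outside codimension two, choose a minimal one
$$G'=A_1\oplus\dots\oplus A_s .$$
Put $F'=F\cap G'$. Then $e(F')=-e(Q)=e(F)$.

Let $K_j\subset A_j$ be the projection of $F'\cap(A_1\oplus\dots\oplus A_j)$. The
$K_j$ are the graded pieces of a filtration of $F'$. If we had $K_j=A_j$ outside
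codimension two, then $A_j$ could be omitted from $G'$. So, by the stability of
$A_j$, every nonzero $K_j$ has $e(K_j)<0$. Hence $e(K_j)\leqslant-1/b$, where $b$
is the denominator of $\mu$. It follows that at most $b\delta$ of the $K_j$ are
nonzero, and $F'$ has bounded rank.

Every quotient of $F'$ has $e\geqslant-\delta$, so
$\mu_{\max}(F'^\vee)\leqslant\delta-\mu$. By (F3), the spaces
$\Hom(F',G_i)=\Hom(G_i^\vee,F'^\vee)$ have bounded dimension. The inclusion of
$F'$ in $G'=\bigoplus G_i\otimes V'_i$ is given by tensors in
$\Hom(F',G_i)\otimes V'_i$. So it factors through a summand
$G''=\bigoplus G_i\otimes V''_i$ with $\dim V_i''\leqslant\dim\Hom(F',G_i)$.
Writing $G'=G''\oplus L$, where $L$ is a sum of copies of the $G_i$, we get
$$Q^{\vee\vee}\cong Q''\oplus L,\qquad Q''=(G''/F')^{\vee\vee}.$$
The sheaf $Q''$ has bounded rank and $\mu_{\max}(Q'')\leqslant\mu+\delta$. By (F3)
again, $\Hom(G_i,Q'')$ has bounded dimension.

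Since $\Hom(G_i,F)=0$, the space $V_i$ injects into $\Hom(G_i,Q^{\vee\vee})$.
Therefore
$$\rk G\leqslant\rk L+\sum_i\rk G_i\cdot\dim\Hom(G_i,Q'').$$
As $\rk L\leqslant\rk Q$, the last sum bounds $\rk F$. If $\delta=0$, then $F'$,
$G''$ and $Q''$ vanish, and so does this sum.
\end{proof}

We can now construct the bundle. Fix $t\geqslant0$ such that all $G_i(t)$ are
globally generated. Fix distinct smooth irreducible $D,D'\in|H|$, let $f$ be an
equation of $D$, and put $\delta=H^n$. Define
$$m=\Big\lceil\big(2\,(n-1)!\,N\big)^{1/(n-1)}\Big\rceil,\qquad m'=m+2t,\qquad
\theta_N=(1-u)(u^{m'-1}-u^{-m}).$$
Then $\ch(\theta_N)=(1-e^{-H})(e^{(1-m')H}-e^{mH})$. For $j<n$ the coefficient of
$H^j$ is $O(m^{n-2})$. The coefficient of $H^n$ is
$$\big((-1)^{n-1}-1\big)\frac{m^{n-1}}{(n-1)!}+O(m^{n-2}).$$
This gives the limit in the statement.

By Riemann--Roch and Serre vanishing, $h^0(D,G_i^\vee(m))$ and
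$h^0(D',G_i(m'-1))$ are both asymptotic to $2N\delta\rk G_i$. So for $N\gg0$ they
exceed $N$, and hence $\dim V_i$. We also assume that $N\geqslant n$, that the
$G_i^\vee(m)$ are globally generated, and that $H^1(X,G_i^\vee(m-1))=0$. None of
these conditions involves the multiplicities.

\medskip
\emph{The first transformation.}
A map $q\colon G\to\oo_D(m)$ is a collection of linear maps
$V_i\to\Hom(G_i,\oo_D(m))$. For general $q$ these are all injective, and $q$ is
surjective. Let $B_1=\ker q$.

We claim that $B_1(m')$ is globally generated. Lift $q$ to
$\bar q\colon G\to\oo_X(m)$. Multiplication by $f$ and contraction with $\bar q$
define a map
$$G(-1)\oplus(\textstyle\bigwedge^2G)(-m)\longrightarrow B_1 .$$
Away from $D$ the first summand surjects. Near a point of $D$ we can choose a
frame $e_1,\dots,e_N$ of $G$ in which $\bar q$ is the first coordinate. Then $B_1$
is generated by $fe_1,e_2,\dots,e_N$, which all lie in the image. So the map is
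surjective, and its source twisted by $m'$ is globally generated.

\medskip
\emph{The second transformation.}
By the claim, a general $q'\in H^0(D',B_1(m'))$ is a surjection
$B_1^\vee\to\oo_{D'}(m')$. Its restriction to $G^\vee\subset B_1^\vee$ is a
collection of linear maps
$$V_i^\vee\to\Hom(G_i^\vee,\oo_{D'}(m')).$$
These are all injective if $q'$ is $f$ times a general element of
$H^0(D',G(m'-1))$. Hence they are injective for general $q'$. Let
$E=(\ker q')^\vee$. By (\ref{class}) we have $[E]=[G]+\theta_N$.

\medskip
\emph{Stability.}
Let $0\neq F\subsetneq G$ be saturated, and let $a,a'$ be as in Lemma
\ref{degree}. By the injectivity properties of $q$ and $q'$, and since
$F^\perp\subset F_1^\perp$,
\begin{align*}
a=0&\ \Longrightarrow\ \Hom(G_i,F)=0\ \text{ for all }i,\\
a'=0&\ \Longrightarrow\ \Hom(G_i^\vee,F^\perp)=0\ \text{ for all }i .
\end{align*}
Lemma \ref{small} applies also to $F^\perp\subset G^\vee$, with the bundles
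$G_i^\vee$ and some constants $R'(\delta)$. The number which plays the role of
$e(F)$ there is $\deg F^\perp+\mu\rk F^\perp$, and it equals $e(F)$.

Suppose that $e(\widetilde F)=e(F)+(1-a-a')\delta\geqslant0$. As
$e(F)\leqslant0$, there are two cases. If $a+a'=1$, then $e(F)=0$. Lemma
\ref{small} then gives $F=0$ or $F^\perp=0$, which is excluded. If $a=a'=0$, then
$e(F)\geqslant-\delta$, and so
$$N=\rk F+\rk F^\perp\leqslant R(\delta)+R'(\delta).$$
This fails for $N\gg0$. Hence $E$ is stable. \qed

\section{The general case}

We can now state and prove the main result.

\begin{thm}
\label{main}
Suppose that $n\geqslant3$, and let $\eta\in K(X)$ have positive rank. Assume
that there are a polystable vector bundle $G$ and a rational number
$\varepsilon>0$ such that
$$\nu_1(\eta)\equiv\nu_1(G),\qquad\nu_2(\eta)\equiv\nu_2(G)-\varepsilon H^2 .$$
Then $k\eta$ is the class of a stable vector bundle for every $k\gg0$.
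\end{thm}

The statement in the introduction is the case $G=\oo_X$.

\subsection{Proof of the theorem}

The group $\Pic^0(X)$ is divisible. After twisting $G$ by one of its elements,
which preserves the hypothesis, we may assume that $\nu_1(\eta)=\nu_1(G)$.

Let $\beta=\sum_{j=2}^n\beta_jH^j$, with $\beta_j\in\qq$ and
$\beta_2<\varepsilon$. The class $(\nu(\eta)+\beta)\cdot\nu(G)^{-1}$ satisfies the
hypothesis of Proposition \ref{polyst}. Tensoring with $G$, we see that
\begin{equation}
\label{near}
\nu(\eta)+\beta=\nu(B)\quad\text{for some polystable vector bundle }B .
\end{equation}

Consider the lattice $\Lambda=\zz\eta\oplus J\subset K(X)$, of rank $n$, and
identify $\Lambda\otimes\qq$ with its image under $\ch$. Put
$$\omega=\nu(\eta)-\kappa H^n .$$
This point lies in the affine hyperplane of classes of rank one. Because
$n\geqslant3$, every rational point of the hyperplane close to $\omega$ is of the
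form (\ref{near}). So there are polystable bundles $B_1,\dots,B_n$ whose classes
form a basis of $\Lambda\otimes\qq$ in which $\omega$ has positive coordinates.
Replacing each $B_j$ by a direct sum of copies of itself, we may assume that
$[B_j]\in\Lambda$. These classes span a sublattice $\Lambda_0$ of finite index.

Apply Proposition \ref{fixed} to $n\eta$ and to $(n+1)\eta$. It provides finitely
many stable bundles $B_{n+1},\dots,B_s$ whose classes lie in $\Lambda$ and generate
it as a group. Let $\mathcal M\subset\Lambda$ be the monoid generated by
$[B_1],\dots,[B_s]$. Its image in the finite group $\Lambda/\Lambda_0$ is a
generating submonoid, and so is the whole group. Choose a finite set
$\mathcal R\subset\mathcal M$ of representatives for $\Lambda/\Lambda_0$.

All the $B_j$ have the same slope as $\eta$. Let $G_1,\dots,G_l$ be their stable
summands, and let $\theta_N$ be given by Proposition \ref{stabil}. Put
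$r=\rk\eta$ and
$$\lambda_k=k\eta-\theta_{kr}\in\Lambda .$$
Choose $\tau_k\in\mathcal R$ with $\lambda_k-\tau_k\in\Lambda_0$. Then
$(\lambda_k-\tau_k)/(kr)$ tends to $\omega$. So for $k\gg0$ the coordinates of
$\lambda_k-\tau_k$ in the basis $[B_1],\dots,[B_n]$ are positive integers, and
$\lambda_k\in\mathcal M$.

Thus $\lambda_k$ is the class of a direct sum of copies of the $G_i$, of rank
$kr$. By Proposition \ref{stabil}, $k\eta=\lambda_k+\theta_{kr}$ is the class of a
stable vector bundle for all $k\gg0$. \qed

\subsection{The Chern characters of stable vector bundles}

In the corollaries we assume $n\geqslant3$. The first one replaces the generation
statement of \cite{mis} by a statement about a single bundle.

\begin{cor}
\label{cycles}
Let $\alpha\in\bigoplus_{p\geqslant3}\chow^p_\qq(X)$. For every rational
$\varepsilon>0$ there is a stable vector bundle $E$ with trivial determinant and
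$$\ch(E)=\rk(E)\cdot(1-\varepsilon H^2+\alpha).$$
\end{cor}

\begin{proof}
Choose $\eta$ with $\nu(\eta)=1-\varepsilon H^2+\alpha$. Its determinant is
torsion. Apply the theorem with $G=\oo_X$ and with $k$ sufficiently divisible.
\end{proof}

Over $\mathbb C$ these bundles carry irreducible Hermite--Einstein connections. So
a class $\alpha\in H^{2p}(X,\qq)$ with $p\geqslant3$ is algebraic if and only if
$1-\varepsilon H^2+\alpha$ is proportional to the Chern character of a
Hermite--Einstein bundle, for one or equivalently for every rational
$\varepsilon>0$.

\begin{cor}
\label{proj}
Let $\eta\in K(\pp^n)$ have positive rank and integral slope. Then $k\eta$ is the
class of a stable vector bundle for all $k\gg0$ if and only if $\Delta(\eta)>0$.
If $\Delta(\eta)\leqslant0$, no multiple of $\eta$ of rank at least two is the
class of a stable vector bundle.
\end{cor}

\begin{proof}
After a twist, $c_1(\eta)=0$. If $c_2(\eta)>0$ we apply the theorem. A stable
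bundle with $c_1=0$ has $c_2\geqslant0$ by Bogomolov's inequality
\cite[Theorem 7.3.1]{hl}. If $c_2=0$, we may assume that the ground field is
$\mathbb C$. The bundle then comes from an irreducible unitary representation of
$\pi_1(\pp^n)$ by \cite{mr}, and so has rank one.
\end{proof}

Let $N^p$ be the real vector space of cycles of codimension $p$ modulo numerical
equivalence. Let
$$\Sigma\subset N^1\times N^2\times\dots\times N^n$$
be the closure of the set of points $(\nu_1(E),\dots,\nu_n(E))$, for $E$ a stable
vector bundle.

\begin{cor}
\label{cyl}
We have $\Sigma=\Sigma'\times N^3\times\dots\times N^n$ for a closed set
$\Sigma'\subset N^1\times N^2$, which is mapped into itself by translation by
$-tH^2$ for $t\geqslant0$. If $\dim N^2=1$ and $L$ is the class of a line bundle,
the fibre of $\Sigma$ over $L\in N^1$ is defined by Bogomolov's inequality
$(L^2-2\nu_2)\cdot H^{n-2}\geqslant0$ alone.
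\end{cor}

\begin{proof}
Let $G$ be stable. By the theorem, $\nu(G)-\varepsilon H^2+\alpha$ gives a point of
$\Sigma$ for all $\varepsilon$ and $\alpha$ as in Corollary \ref{cycles}. Passing
to the closure proves the first statement. For the second, Bogomolov's inequality
gives one inclusion, and the case $G=L$ gives the other.
\end{proof}

The condition $\dim N^2=1$ holds for every threefold of Picard number one, such as
the quintic, and for every complete intersection of dimension at least five.
Without this condition, the case $c_1=0$ is governed by a convex cone. Let
$\mathcal C\subset N^2$ be the closure of the set of classes $-\nu_2(G)$, for $G$ a
polystable bundle with $c_1(G)$ numerically trivial.

\begin{cor}
\label{cone}
The set $\mathcal C$ is a convex cone with $H^2$ in its interior. Let
$\xi=1+\xi_2+\dots+\xi_n$ be a rational numerical class. For $\xi$ to be the
numerical class of $\nu(E)$ with $E$ a stable vector bundle, it is necessary that
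$-\xi_2$ lie in $\mathcal C$, and sufficient that it lie in the interior of
$\mathcal C$.
\end{cor}

\begin{proof}
Let $\mathcal C_0$ be the set of which $\mathcal C$ is the closure. Tensor products
show that it is closed under sums. The bundles
$G^{\oplus a}\oplus\oo_X^{\oplus b}$ show that it is closed under multiplication by
rational numbers in $[0,1]$. So it is a convex cone over $\qq$, and it contains
every rational point in the interior of $\mathcal C$. It contains $H^2$ by
Proposition \ref{polyst}. For every rational $\gamma\in N^2$ it contains
$\gamma+cH^2$ for some $c$, by Proposition \ref{fixed}. Hence $H^2$ is an interior
point.

Necessity is clear. If $-\xi_2$ is an interior point, then
$-\xi_2-\varepsilon H^2\in\mathcal C_0$ for a small rational $\varepsilon>0$. Let
$G$ be a corresponding polystable bundle, and note that $\nu_1(G)\equiv0$. We apply
the theorem to a class $\eta$ with
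$\nu(\eta)=1+\nu_2(G)-\varepsilon H^2+\alpha$, where $\alpha$ is a cycle
representing $\xi_3+\dots+\xi_n$.
\end{proof}

\begin{rmk}
The theorem is false for $n=2$. A stable bundle on $\pp^2$ of rank $r\geqslant2$
with $c_1=0$ has $h^0=h^2=0$. So $\chi=r-c_2\leqslant0$, and no $\varepsilon<1$
occurs. Propositions \ref{fixed}, \ref{polyst} and \ref{stabil} all hold on
surfaces, but there the error $\kappa H^n$ changes the discriminant.

Corollary \ref{proj} shows that one cannot take $\varepsilon=0$. Nor can one take
$k=1$. Indeed, stable bundles with given rank, $c_1$ and $c_2$ form a bounded family
\cite{marb}, so their higher Chern classes take only finitely many numerical
values.
\end{rmk}

\begin{rmk}
We have not determined the set $\Sigma'$ in general, not even on $\pp^3$ at
non-integral slopes. The proof gives no explicit bound for $k$. It uses
characteristic zero in an essential way, through (F1).
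\end{rmk}

\end{document}
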